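# Optimal symbolic codings of toral translations and nilsystems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Host, Kra and Maass asked for the least word complexity of a subshift that has a given minimal nilsystem as a factor. For toral translations this is the classical search for higher-dimensional Sturmian sequences. We show that every minimal translation of every torus has a natural coding of linear complexity, with bounded remainder sets at all scales. For every minimal nilsystem we determine the least complexity up to a power of $\log n$, and we prove that logarithmic factors are unavoidable. Nilfactors other than rotations first appear at complexity $n(\log n)^{2+o(1)}$ in the topological category, and at $n(\log n)^{1+o(1)}$ in the measurable category.

## 1. Introduction

Write $\mathcal C_Y(n)$ for the number of words of length $n$ in a subshift $(Y,S)$. Let $X=G/\Gamma$, $Tx=\tau x$, be an infinite minimal nilsystem with Haar measure $\mu$. Put
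$$A=\mathrm{Ad}_\tau,\qquad p=\sum_{j\ge1}\operatorname{rank}(A-I)^j .$$
Host, Kra and Maass [HKM] proved that the number of Bowen balls of length $n$ needed to cover $X$ has order $n^p$. They deduced that a transitive subshift with $\liminf \mathcal C_Y(n)/n<\infty$ has no topological nilfactors other than rotations. Their Question 2 asks for a subshift of minimal complexity having $X$ as a factor.

### Previous results

*Tori.* Sturmian sequences code circle rotations with complexity $n+1$. The search for analogues on $\mathbb T^d$ goes back to Rauzy [R].

- Almost every translation of $\mathbb T^2$ has a natural coding of complexity $2n+1$. This is due to Berthé, Steiner and Thuswaldner [BST] and to Pytheas Fogg and Noûs [PN], using the algorithm of [CLL].
- Almost every translation of $\mathbb T^3$ has a natural coding with bounded remainder sets at all scales [BST].
- Every minimal translation of $\mathbb T^d$ has a natural coding of complexity of order $n^d$; see [BCCSY]. Polytopal partitions cannot do better [Ch].
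- Every natural coding has complexity at least $dn+1$ [BB].

The first two results rely on continued fraction algorithms with negative second Lyapunov exponent. Berthé and Labbé [BL] posed the underlying combinatorial problem: construct uniformly balanced words of linear complexity with arbitrary letter frequencies.

*Higher step.* The Weyl system
$$T(x_1,\dots,x_d)=(x_1+\alpha,\ x_2+x_1,\ \dots,\ x_d+x_{d-1})\tag{1}$$
on $\mathbb T^d$ has $p=d(d-1)/2$. Its known coding has complexity of order $n^{p+d}$ [AM], [DDMP]. For $d=2$, the *skew shift*, the optimal complexity was thus known only to be superlinear and at most cubic.

### New results

**Theorem A.** *For every $d\ge1$ there is a constant $C_d$ with the following properties.*

1. *For every probability vector $f\in\mathbb R^{d+1}$ there is an infinite word on $d+1$ letters with at most $C_dn$ factors of each length $n$, in which the letter counts of each prefix of length $N$ are within $C_d$ of $Nf$.*
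2. *Every minimal translation $x\mapsto x+\alpha$ of $\mathbb T^d$ has a natural coding $Y$ on $d+1$ letters with $\mathcal C_Y(n)\le C_dn$ for all $n\geq1$. The subshift $Y$ is minimal and uniquely ergodic, and its factor map onto $\mathbb T^d$ is one-to-one over almost every point. Every cylinder is a bounded remainder set.*

As in [BST], a *natural coding* is the coding by compact sets $F_1,\dots,F_{d+1}\subset\mathbb R^d$ whose $\mathbb Z^d$-translates tile $\mathbb R^d$. Each $F_a$ is the closure of its interior and has null boundary, and $F_a+t_a\subset\bigcup_bF_b$ for some $t_a\equiv\alpha \pmod{\mathbb Z^d}$.

For a nilsystem, let $\rho$ be the distance coming from a right-invariant Riemannian metric on $G$, truncated at $1$. Put $\rho_n(x,x')=\max_{|t|\le n}\rho(T^tx,T^tx')$. For a fixed small $\varepsilon_0>0$ define
$$\Phi(n)=n^p\sum_{|t|\le n}\mu\{x:\rho_n(T^tx,x)<\varepsilon_0\}.$$
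Thus $n^p\le\Phi(n)\le3n^{p+1}$.

**Theorem B.** *Let $X$ be any infinite minimal nilsystem. Every subshift having $X$ as a topological factor satisfies $\mathcal C_Y(n)\gtrsim\Phi(n)$. Some minimal subshift having $X$ as a topological factor satisfies $\mathcal C_Y(n)\lesssim\Phi(n)(\log n)^{C}$, where $C$ depends on $X$.*

If $G$ is connected and nonabelian, then $\Phi(n)\lesssim n^p(\log n)^2$ for almost every $\tau$. In particular, almost every Heisenberg nilrotation is a factor of a subshift of complexity $n(\log n)^{O(1)}$. In general the answer depends on arithmetic. For the skew shift the optimal upper growth exponent is $2-2/w(\alpha)$, where $w(\alpha)\in[2,\infty]$ is the irrationality exponent. See Proposition 4.2.

As in [HKM], assume that $G$ is generated by $\tau$ and its identity component, which is simply connected. Let $s$ be the nilpotency class of $G$, and let $\mathfrak g_j$ be the Lie algebra of the $j$-th term $G_j$ of its lower central series. If $X$ is not a rotation, then $0\neq(A-I)\mathfrak g_{s-1}\subset\mathfrak g_s$ [HKM, Lemma 4.4 and proof of Lemma 5.1]. Hence there is a largest $r\ge2$ with $\mathfrak g_s\cap\operatorname{range}(A-I)^{r-1}\ne0$. For (1) we have $r=d$.

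**Theorem C.** *Let $X$ be a minimal nilsystem that is not a rotation.*

1. *If $X$ is a topological factor of a subshift $Y$, then $\limsup \mathcal C_Y(n)/(n^p(\log n)^r)=\infty$.*
2. *If $(X,\mu)$ is a measurable factor of a subshift $Y$ with an ergodic measure, then $\limsup\mathcal C_Y(n)/(n\log n)=\infty$.*
3. *Let $\alpha$ be badly approximable, $d\geq2$ and $\eta>0$. The system (1) is a topological factor of a minimal subshift of complexity $O(n^p(\log n)^{d+\eta})$. The skew shift is a measurable factor of a subshift of complexity $O(n(\log n)^{1+\eta})$ with an ergodic measure.*

So complexity $O(n\log^2n)$ excludes all topological nilfactors other than rotations, and complexity $O(n\log n)$ excludes all measurable ones. Neither exponent can be increased.

We do not obtain the exact value $dn+1$ in Theorem A. The extensions in Theorems B and C are not claimed to be almost one-to-one.

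Section 3 uses the $S$-adic framework of [BST], [PN] and the idea of overlap coincidences from substitution theory [So]. The difference between the two thresholds is an $\ell^1$ versus $\ell^2$ phenomenon, analogous to the one for eigenvalues in [BDM].

## 2. Balanced words of linear complexity

In Sections 2 and 3 there are $m=d+1$ letters, and constants depend only on $m$ unless stated otherwise. Let $P(w)\in\mathbb N^m$ be the vector of letter counts of a word $w$, where $0\in\mathbb N$.

Call $w$ *$C$-linear* if it has at most $Cn$ factors of each length $n\ge1$. Call it *$C$-good* if, in addition, every prefix $u$ satisfies
$$\Big\|P(u)-\tfrac{|u|}{|w|}P(w)\Big\|_1\le C.$$
The empty word is good.

**Theorem 2.1.** *For each $m$ there is $K_m$ such that every $b\in\mathbb N^m$ equals $P(w)$ for some $K_m$-good word $w$.*

Theorem A(1) follows by letting $\|b\|_1\to\infty$ with $b/\|b\|_1\to f$ and taking a limit of the words.

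The proof is by induction on $m$, the case $m=1$ being trivial. We construct a continued fraction expansion in which each step stays near a rational hyperplane with bounded coefficients. Each step is then a problem on $m-1$ letters.

**Lemma 2.2.** *(a) A concatenation of $j$ words, each $C$-linear, is $j(C+1)$-linear.*

*(b) Let $w$ be $C$-linear, and let $\sigma$ be a morphism with $1\le Q\le|\sigma(a)|\le KQ$ for all letters $a$. Then $\sigma(w)$ has at most $3K(C+1)n$ factors of each length $n\ge Q$. If there are $j$ letters and each $\sigma(a)$ is $C$-linear, then $\sigma(w)$ is $O_{C,K,j}(1)$-linear.*

*Proof.* For (a), fewer than $n$ factors of length $n$ cross each junction.

For (b), put $l=\lceil n/Q\rceil+1\le3n/Q$. A factor of length $n$ is determined by a position in its first block, together with a factor of $w$ of length $l$ or a shorter suffix of $w$. This gives at most $KQ(C+1)l$ factors. Factors shorter than $Q$ lie in some $\sigma(a)\sigma(a')$, to which (a) applies. ∎

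**Lemma 2.3.** *Assume Theorem 2.1 for $m-1$ letters. Let $\xi\in\mathbb Z^m\setminus\{0\}$ and $b\in\mathbb N^m$ satisfy $\|\xi\|_\infty\le L$ and $|\xi\cdot b|\le L$. Then $b=P(w)$ for an $O_L(1)$-good word $w$.*

*Proof.* For each $i$ with $\xi_i=0$, subtract $b_ie_i$ from $b$. Call the other indices active.

As long as there are active $i,j$ with $\xi_i>0>\xi_j$, subtract the largest multiple of $|\xi_j|e_i+\xi_ie_j$ that leaves a nonnegative vector. One of the two coordinates is then less than $L$. Deactivate one such index.

At the end at least one index is active, all active indices have $\xi_i$ of the same sign, and the inactive coordinates are less than $L$. The value of $\xi$ has not changed, so the remainder $b_0$ is $O_L(1)$. Thus
$$b=b_0+\sum_{i\le m-1}a_ig_i,\qquad a_i\in\mathbb N,\quad g_i\in\mathbb N^m,\quad 1\le\|g_i\|_1\le2L.$$
Take a $K_{m-1}$-good word with counts $(a_i)$. Replace each letter $i$ by a fixed word with counts $g_i$, and append a word with counts $b_0$. The result is $O_L(1)$-linear by Lemma 2.2. Its prefixes $u$ satisfy $P(u)=tb+O_L(1)$ for some $t\in[0,1]$. Summing coordinates shows that we may take $t=|u|/|w|$. ∎

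Fix a positive probability vector $f$ with rationally independent coordinates. Put $H(z)=\sum z_i$, called the *height*, and $x(z)=z-H(z)f$. The map $x$ is injective on $\mathbb Z^m$.

A basis $B$ of $\mathbb Z^m$ is *admissible* if $f$ lies in its positive cone and its heights lie in $[Q,2Q]$, where $Q=Q(B)>0$ is the least height. Let $\|\cdot\|_B$ be the $\ell^1$ norm in the coordinates of $B$, and put
$$\langle z\rangle_B=\|x(z)\|_B .$$
For admissible $B$ we have $\|f\|_B\le1/Q$, and therefore $\langle z\rangle_B\le3\|z\|_B$. Expanding $x(z)$ in a second basis $B'$ gives
$$\langle z\rangle_B\le\Big(\max_{b\in B'}\langle b\rangle_B\Big)\langle z\rangle_{B'}.\tag{2}$$

**Lemma 2.4.** *There is $L=L(m)$ with the following property. For every admissible $B$ there are an admissible $B'$ and a nonzero integer linear form $\xi$ such that $\langle b\rangle_B\le\frac12$ for $b\in B'$ and $|\xi(b)|\le L$ for $b\in B\cup B'$.*

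*Proof.* Let $L_0$ be large. The implied constants below do not depend on it. For a linear form put $\|\zeta\|=\max_{b\in B}|\zeta(b)|$. Among the nonzero integer forms with $\|\xi\|\le L_0$, choose one minimizing $|\xi(f)|$. It is primitive, and we may assume $\xi(f)=1/N>0$. Let $V=\mathbb Z^m\cap\ker\xi$.

*A basis of $V$.* The set $x(V)$ is a lattice in $\ker H$. Its dual consists of the restrictions of the forms
$$\zeta'=\zeta-N\zeta(f)\,\xi,\qquad \zeta\text{ an integer form}.$$
Subtracting an integer multiple of $\xi$ from $\zeta$, we may assume $|N\zeta(f)|\le\frac12$. If $\zeta'\ne0$, the choice of $\xi$ forces $\|\zeta\|>L_0$, so $\|\zeta'\|\ge L_0/2$. For $b\in B$ we have $\zeta'(b)=\zeta'(x(b))$ and $\|x(b)\|_B\le3$. Hence every nonzero dual vector has norm at least $L_0/6$ as a form on $(\ker H,\|\cdot\|_B)$.

By Mahler's transference theorem [Ca, Chapters V and VIII], a lattice whose nonzero dual vectors have norm at least $\lambda$ has a basis of vectors of norm $O(1/\lambda)$. So $V$ has a basis $u_1,\dots,u_{m-1}$ with $\langle u_i\rangle_B=O(1/L_0)$. From $0=\xi(u_i)=H(u_i)/N+\xi(x(u_i))$ we get $H(u_i)=O(N)$.

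*A cone around $f$.* Let $D=D(m)$ be a large integer. The point $DNf$ lies in a lattice parallelepiped of the hyperplane $\{\xi=D\}$ with edges $u_i$. It therefore lies in the convex hull of $m$ affinely independent vertices $c_1,\dots,c_m$. Their determinant is nonzero and $O(1)$. Moreover
$$\langle c_i\rangle_B=O(1/L_0),\qquad H(c_i)=DN+O(N),$$
where the last implied constant does not depend on $D$. Choose $D$ so that $N\le H(c_i)\le2DN$. Then $H\ge(N/D)\xi$ on the cone of the $c_i$, so every nonzero lattice point of this cone has height at least $N/D$.

*Making it unimodular.* If $|\det(c_i)|>1$, there is a nonzero lattice point $c=\sum a_ic_i$ with $0\le a_i<1$. Write $f=\sum\lambda_ic_i$. Replace by $c$ the vector $c_i$ that minimizes $\lambda_i/a_i$ among those with $a_i>0$. The new cone lies in the old one, contains $f$, and has smaller nonzero determinant.

After $O(1)$ steps we have a basis of $\mathbb Z^m$ whose heights are all comparable to $N$. Let $c$ be its member of least height. Subtract from each other member the multiple of $c$ that brings its height into $[H(c),2H(c))$. These multiples are $O(1)$, and the cone only grows.

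The resulting basis $B'$ is admissible. Its members are combinations of the original $c_i$ with coefficients $O(1)$. So $\xi(b)=O(1)$ and $\langle b\rangle_B=O(1/L_0)$ on $B'$. Now fix $L_0$ large enough. ∎

Consider any sequence of admissible bases $B_k=(b^k_a)_a$, with $B_0$ the standard basis and $\langle b\rangle_{B_k}\le\frac12$ for $b\in B_{k+1}$. Write $Q_k=Q(B_k)$ and $\langle\cdot\rangle_k=\langle\cdot\rangle_{B_k}$. By (2) and the injectivity of $x$, we have $Q_k\to\infty$.

For a word $u$ put $P_k(u)=\sum_ib^k_{u_i}$. Suppose that substitutions $\sigma_k$ satisfy $P_k(\sigma_k(a))=b_a^{k+1}$ and the following two conditions.

- **(D)** Every prefix $u$ of $\sigma_k(a)$ has $\langle P_k(u)\rangle_k\le R$.
- **(L)** Every $\sigma_k(a)$ is $C$-linear.

Put $W_k=\sigma_0\cdots\sigma_{k-1}$. Then $Q_k\le|W_k(a)|\le2Q_k$.

**Lemma 2.5.** *Every prefix $u$ of $\sigma_k\cdots\sigma_{l-1}(a)$, $l>k$, has $\langle P_k(u)\rangle_k\le2R$. Every $W_l(a)$ is $O_C(1)$-linear.*

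*Proof.* We can write $P_k(u)=\sum_{k\le j<l}P_j(u_j)$, where $u_j$ is a prefix of some $\sigma_j(a_j)$. By (2), the $j$-th term contributes at most $2^{k-j}R$.

For the second claim, the case $n\ge Q_l$ is trivial. Otherwise choose $k<l$ with $Q_k\le n<Q_{k+1}$. Every factor of length $n$ lies in one of the $m^2$ words $W_k(\sigma_k(a')\sigma_k(a''))$. Apply Lemma 2.2. ∎

*Proof of Theorem 2.1.* Given $b\neq0$, put $N=\|b\|_1$ and choose $f$ as above with $\|Nf-b\|_1\le1$. Iterate Lemma 2.4 from the standard basis.

The $B_k$-coordinates of $b^{k+1}_a=H(b_a^{k+1})f+x(b_a^{k+1})$ are integers greater than $-1$, so they are nonnegative. Lemma 2.3, applied in these coordinates, gives $O(1)$-good words $\sigma_k(a)$. They satisfy (D) and (L) with constants depending only on $m$.

By Lemma 2.5, the prefix of length $N$ of a long $W_l(a)$ is $O(1)$-linear, and its prefixes satisfy $P(u)=|u|f+O(1)$. Changing $O(1)$ letters makes its count vector equal to $b$. Each change adds at most $n$ factors of length $n$. ∎

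## 3. Natural codings of all toral translations

Fix $f$ and the sequence of bases obtained by iterating Lemma 2.4. We pass to a sparse subsequence, and use Theorem 2.1 to build new substitutions that force coincidences. Given a basis $B$, regard a word as a lattice path from $0$ with steps in $B$.

**Lemma 3.1.** *There are $R,C,c>0$, depending only on $m$, with the following property. Let $B$ be a basis in the sequence, let $B'=(b'_a)$ be a sufficiently late one, and put $Q=Q(B')$. Then there are paths $\sigma(a)$ from $0$ to $b'_a$, with steps in $B$, that satisfy (D) and (L). Each contains every letter, and begins and ends with the letter $1$. Moreover:*

**(O)** *If $\delta\in\mathbb Z^m$, $\langle\delta\rangle_{B'}\le4R$ and $0\le H(\delta)\le H(b'_a)-Q/2$, then for every $a'$ the paths $\sigma(a)$ and $\delta+\sigma(a')$ share edges of total height at least $cQ$.*

*Proof.* Inequalities and integer parts of vectors refer to the coordinates of $B$. A vector of large height and bounded $\langle\cdot\rangle_B$ has large positive coordinates. We fix $R$ at the end. Let
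$$\mathcal D=\{\delta\in\mathbb Z^m:\ 0<H(\delta)\le2Q,\ \langle\delta\rangle_{B'}\le4R\}.$$
Its members have $\|\delta\|_{B'}\le4R+2$, so $|\mathcal D|\le D_0(m,R)$. By (2), as $B'$ moves along the sequence, $\langle\delta\rangle_B\to0$ uniformly on $\mathcal D$, and hence $H(\delta)\to\infty$. We may therefore assume that
$$\langle\delta\rangle_B\le1,\qquad0\le\delta\le2H(\delta)f\qquad(\delta\in\mathcal D).$$
For the same reason, we may assume that the only $\delta$ of height $0$ in (O) is $0$.

Put $\kappa=1/(1000D_0)$. Choose numbers $t_\delta\in[Q/10,Q/5]$ so that the sets $\{t_\delta,t_\delta+H(\delta)\}$, $\delta\in\mathcal D$, are at mutual distance at least $10\kappa Q$. This can be done one at a time, since each earlier choice excludes length at most $80\kappa Q$. Put $z_\delta=\lfloor t_\delta f\rfloor$. For each $\delta$ we now prescribe one or two pieces of a path $U$.

*Case 1: $H(\delta)\ge2\kappa Q$.* Take a $K_m$-good word with counts $\lfloor\kappa Qf\rfloor$. Place one copy at $z_\delta$ and another at $z_\delta+\delta$.

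*Case 2: $H(\delta)<2\kappa Q$.* Put $b=\lfloor9\kappa Qf\rfloor$ and $N=\lfloor2\kappa Q/H(\delta)\rfloor$. Then $b\ge2N\delta$. The vectors
$$v_j=\lfloor(b+(j,\dots,j))/N\rfloor,\qquad0\le j<N,$$
sum to $b$ and take at most $m+1$ values. They satisfy $v_j\ge2\delta$ and $\|v_j-b/N\|_B\le m$.

Represent a value $v$ by the block $uuw_v$, where $u$ and $w_v$ are $K_m$-good words with counts $\delta$ and $v-2\delta$. Order the $N$ blocks according to a $K_{m+1}$-good word, and place the result at $z_\delta$. It is $O(1)$-linear by Lemma 2.2. The sum of its first $j$ blocks is within $mK_{m+1}$ of $jb/N$. In each block, the second copy of $u$ is the translate of the first by $\delta$.

In both cases, the prescribed pieces share with their $\delta$-translates edges of total height at least $\kappa Q/2$. Different pieces occupy height intervals at distance at least $\kappa Q/2$ from each other. Start at $0$ with the letter $1$, then join the pieces in order of height by $K_m$-good words, ending at $\lfloor3Qf\rfloor$. This defines $U$.

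Every vertex $z$ of $U$ has $\langle z\rangle_B\le R_0$, where $R_0$ depends only on $m$ and **not** on $R$. Indeed, $\langle\lfloor tf\rfloor\rangle_B\le3m$ for all $t$, and $\langle\delta\rangle_B\leq1$, so all endpoints of the good words used satisfy such a bound. Along a $K_m$-good word, $\langle\cdot\rangle_B$ exceeds its larger endpoint value by at most $3K_m$.

To form $\sigma(a)$, follow $U$ to its last vertex of height at most $H(b'_a)-Q/8$. Then reach $b'_a$ by a $K_m$-good word followed by the letter $1$. Condition (D) holds with $R=R_0+3K_m+4$. Condition (L) holds because $\sigma(a)$ is a concatenation of $O(D_0)$ words, each $O(1)$-linear.

For $\delta\neq0$ as in (O), the shared edges constructed above lie below height $Q/4+H(\delta)\le H(b'_a)-Q/4$. Their translates by $-\delta$ lie below height $Q/4$. So they survive in $\sigma(a)$ and $\delta+\sigma(a')$. For $\delta=0$ use the common prefix. Thus (O) holds with $c=\kappa/2$. ∎

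*Proof of Theorem A(2).* Apply Lemma 3.1 repeatedly, starting from the standard basis. This gives new sequences $B_k,\sigma_k,W_k$. Let $Y$ be the subshift whose words are the factors of the $W_k(a)$. It is minimal because each $\sigma_k(a)$ contains every letter. By Lemma 2.5, $\mathcal C_Y(n)\le C_dn$.

*Step 1: the factor map.* A point $y\in Y$ defines a path by $z_0=0$, $z_{t+1}=z_t+e_{y_t}$. By compactness, $y$ has nested decompositions into words $W_k(a)$, compatible with the $\sigma_k$. Fix such decompositions, and call these words the *level-$k$ tiles*. Uniqueness is not needed.

The vectors $x(z_t)$ are uniformly bounded by Lemma 2.5. By the Gottschalk–Hedlund theorem there is a continuous $\varphi:Y\to\ker H$ with
$$\varphi(Sy)=\varphi(y)+x(e_{y_0}).$$
Let $\Lambda=\mathbb Z^m\cap\ker H$. Then $\pi=\varphi\bmod\Lambda$ is a factor map onto a translation of $\ker H/\Lambda$. In the coordinates $-(z_2,\dots,z_m)$, this is the translation of $\mathbb T^d$ by $(f_2,\dots,f_m)$. Every minimal translation has this form up to $GL_d(\mathbb Z)$: for $d\geq2$, add multiples of one coordinate of $\alpha$ to another until all fractional parts are small.

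Each endpoint of a level-$l$ tile has the word $W_{l-1}(1)$ on both sides. So the shifts of $y$ to such endpoints converge, as $l\to\infty$, to a single point $y^*$ independent of $y$. Normalize $\varphi(y^*)=0$. Compare an endpoint $\gamma$ of a level-$k$ tile with the last level-$l$ endpoint not after it, and let $l\to\infty$. Lemma 2.5 gives $\|\varphi(y)+x(\gamma)\|_{B_k}\le2R$.

*Step 2: the fibres are finite.* Fix $v\in\ker H$. For each $y$ above $v+\Lambda$, translate its path by $\varphi(y)-v\in\Lambda$. Heights do not change, and all level-$k$ endpoints now satisfy
$$\|v+x(\gamma)\|_{B_k}\le2R.\tag{3}$$
There are $O(1)$ lattice points satisfying (3) with $-2Q_k<H(\gamma)\le0$. One such point and the names of three tiles determine $y$ on $[-Q_k,Q_k]$. Letting $k\to\infty$, we see that the fibre has $O(1)$ points.

*Step 3: almost every fibre is a point.* Let $y,y'$ lie in one fibre. Each level-$(k+1)$ tile of $y$ overlaps some level-$(k+1)$ tile of $y'$ in a time interval of length at least $Q_{k+1}/2$. By (3), property (O) applies to the difference of their starting points. So the level-$k$ tiles common to $y$ and $y'$ have lower density at least $c/2$.

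Taking $k$ large, we get for every $n$ that the set of $t$ with $y_{[t-n,t+n]}=y'_{[t-n,t+n]}$ has lower density at least $c/4$. Hence any invariant probability measure on $\{(y,y'):\pi y=\pi y'\}$ gives mass at least $c/4$ to each set $\{y_{[-n,n]}=y'_{[-n,n]}\}$. It therefore gives mass at least $c/4$ to the diagonal.

Suppose the fibres with more than one point had positive measure, and hence full measure by ergodicity. Put the uniform measure on the ordered pairs of distinct points in each fibre, and integrate over the torus. This gives an invariant probability measure with no mass on the diagonal, a contradiction. So almost every fibre is a point, and $Y$ is uniquely ergodic.

*Step 4: the partition.* Put $F_a=\varphi([a])$. Then $F_a+x(e_a)\subset\varphi(Y)$. The sets $F_a+\lambda$, $\lambda\in\Lambda$, form a locally finite closed cover of $\ker H$. A point lying in two of them has more than one preimage under $\pi$, and every boundary point lies in two of them. So overlaps and boundaries are null. Points of $Y$ that are alone in their fibres are dense and map to interior points. Thus $F_a$ is the closure of its interior.

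*Step 5: bounded remainders.* Given a word $w$, take $k$ with $Q_{k-1}\ge|w|$. All level-$k$ tiles begin with $W_{k-1}(1)$. So the number of occurrences of $w$ starting in a level-$k$ tile depends only on its name. Since $B_k$ is a basis, the number of occurrences between level-$k$ endpoints $\gamma,\gamma'$ is a fixed linear function of $\gamma'-\gamma$. By (3), $\gamma'-\gamma=H(\gamma'-\gamma)f+O_k(1)$. So the number of occurrences in any window differs from a fixed multiple of its length by a bounded amount. ∎

## 4. The function $\Phi$ and the lower bound in Theorem B

From now on $d=\dim X$, constants may depend on $X$, and $B_n(E,\varepsilon)$ denotes the open $\varepsilon$-neighbourhood of $E$ for $\rho_n$.

Choose $\varepsilon_*>0$ small. If $\rho(x,x')\le\varepsilon_*$, then $x'=\exp(\xi)x$ for a unique small $\xi=\xi(x,x')$, which depends smoothly on $(x,x')$. We always have $\rho(x,\exp(\xi)x)\le|\xi|$, and $\rho(x,\exp(\xi)x)\ge|\xi|/2$ when $|\xi|\le2\varepsilon_*$.

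If $\rho_n(x,x')\le\varepsilon_*$, induction on $|t|$ gives $\xi(T^tx,T^tx')=A^t\xi$ for $|t|\le n$. The map $t\mapsto A^t\xi$ is a polynomial of degree less than $d$. This gives the first two facts below. The third is the volume estimate of [HKM, Corollaries 4.7 and 5.2].

- **(N1)** $\rho_{n'}\lesssim(n'/n)^d\rho_n$ for $n'\ge n\ge1$.
- **(N2)** If $\rho_n(x,x')\le\varepsilon_*$, $\xi=\xi(x,x')$ and $|t|\le n$, then $|A^t\xi-\xi|\lesssim|t|/n$.
- **(N3)** $\mu(B_n(x,\varepsilon))\asymp\varepsilon^dn^{-p}$ for $\varepsilon\le\varepsilon_*$.

By (N3), a $\rho_n$-ball of radius $\theta\le\varepsilon_*/2$ contains $O((\theta/\varepsilon)^d)$ points that are $\varepsilon$-separated, for $\varepsilon\le\theta$. Fix $K\ge1$ such that $T^t$ is $K$-Lipschitz for $\rho_n$ whenever $|t|\le100n$. Fix $\varepsilon_0\le\varepsilon_*/(20K)$.

Call $E$ an *$(n,\varepsilon)$-packing* if the tubes $\bigcup_{|t|\le n/2}T^tB_n(e,\varepsilon)$, $e\in E$, are pairwise disjoint. Let $M(n)$ be the least size of a set $E$ such that every point visits $B_n(E,\varepsilon_0)$ at some time $|t|\le n$.

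**Lemma 4.1.** *Let $\varepsilon\le\varepsilon_0/(2K)$.*

*(a) Every $(n,\varepsilon)$-packing has size $O(\varepsilon^{-d}\Phi(n)/n)$.*

*(b) If $E$ is maximal among the $(n,\varepsilon)$-packings contained in a set $Z$, then each point of $Z$ visits $B_n(E,2K\varepsilon)$ at some time $|t|\le n$.*

*(c) We have $nM(n)\asymp\Phi(n)$, and $\Phi(n')\lesssim(n'/n)^{d^2+1}\Phi(n)$ for $n'\ge n$.*

*Proof.* Let $R_n(x)$ be the number of *return times* of $x$, that is, times $|t|\le n$ with $\rho_n(T^tx,x)<\varepsilon_0$. Then $\Phi(n)=n^p\int R_n\,d\mu$.

(a) Fix $x$, and consider the pairs $(e,t)$ with $|t|\le n/2$ and $T^tx\in B_n(e,\varepsilon)$. They all have the same $e$, and the difference of two such times is a return time. So there are at most $R_n(x)$ pairs. Integrate and use (N3).

(b) By maximality, the tube of the point meets the tube of some $e\in E$.

(c) Parts (a) and (b) give $nM(n)\lesssim\Phi(n)$. Conversely, let $E$ realize $M(n)$. If $T^tx\in B_n(E,\varepsilon_0)$ with $|t|\leq n$, and $u$ is a return time of $x$, then $T^{t+u}x\in B_n(E,2K\varepsilon_0)$. So $R_n(x)$ is at most the number of visits to the latter set during $[-2n,2n]$. Integrating gives $\Phi(n)\lesssim nM(n)$.

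Finally, by (N1), each $\rho_n$-ball of radius $\varepsilon_0$ is covered by $O((n'/n)^{d^2})$ $\rho_{n'}$-balls of that radius. Hence $M(n')\lesssim(n'/n)^{d^2}M(n)$. ∎

*Proof of the lower bound in Theorem B.* Let $\pi:Y\to X$ be a factor map. Passing to a subsystem, we may assume that $Y$ is minimal. It is infinite.

Consider the undirected Rauzy graph. Its vertices are the words $y_{[-3n,3n]}$, and the word of $y$ is joined to that of $Sy$. It is connected and has more than $n$ vertices. Take a maximal set of vertices at mutual distance greater than $n$. The balls of radius $\lfloor n/2\rfloor$ around them are disjoint and have at least $n/2$ vertices each. So this set has size at most $2\mathcal C_Y(6n+1)/n$. For each of its words $w$, choose a point $y^w$ with that central word.

The word of any $y$ is within distance $n$ of some $w$. Following the path shows that $S^ty$ and $y^w$ agree on $[-2n,2n]$ for some $|t|\le n$. For large $n$, uniform continuity then gives $\rho_n(T^t\pi y,\pi y^w)<\varepsilon_0$. Hence $nM(n)\le2\mathcal C_Y(6n+1)$, and Lemma 4.1(c) finishes the proof. ∎

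**Proposition 4.2.** *(a) If $G$ is connected and nonabelian, then $\Phi(n)\lesssim n^p(\log n)^2$ for Haar-almost every $\tau$.*

*(b) For the skew shift, $\limsup\log\Phi(n)/\log n=2-2/w(\alpha)$.*

*Proof.* (a) Identify $\mathfrak g/\mathfrak g_2$ with $\mathbb R^h$ and the image of $\Gamma$ with $\mathbb Z^h$. Let $\alpha$ be the image of $\log\tau$. Let $\omega\ne0$ be an alternating form on $\mathbb R^h$ given by a coordinate of the bracket in $\mathfrak g_2/\mathfrak g_3$.

Apply (N2), with time $1$, to $\xi(x,T^tx)$. For every return time $t$, and hence for every difference $t$ of return times, there is $a\in\mathbb Z^h$ with
$$|t\alpha-a|\le C,\qquad|\omega(\alpha,a)|\lesssim1/n.$$
Restrict $\alpha$ to a compact set disjoint from the radical of $\omega$. For large $t$ there are $O(t^h)$ relevant vectors $a$, and each form $\omega(\cdot,a)$ has norm comparable to $t$. For each $a$, the conditions $|t\alpha-a|\le C$ and $|\omega(\alpha,a)|\le1/(t\log^2t)$ define a set of measure $O(t^{-h}/(t\log^2t))$.

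By the Borel–Cantelli lemma, for almost every $\alpha$, every positive difference $t$ of return times satisfies $t=O(1)$ or $t\log^2t\gtrsim n$. Thus $R_n\lesssim(\log n)^2$.

(b) Here $T^tx-x=(t\alpha,\ tx_1+\binom t2\alpha)$, and the second coordinate is uniformly distributed when $t\ne0$. So $\Phi(n)/n$ is comparable to the number of points of the unimodular lattice $\{(t/n,\ n(t\alpha-a)):t,a\in\mathbb Z\}$ in a fixed square centred at $0$. This number is comparable to the reciprocal of the shortest vector length, so
$$\Phi(n)\asymp n\Big/\min_{t\ge1}\max(t/n,\ n\|t\alpha\|).$$
If $\|t\alpha\|=t^{1-w}$ and $t=n^\beta$, then $1/\max(t/n,n\|t\alpha\|)=n^{\min(1-\beta,\,(w-1)\beta-1)}$. The exponent is largest at $\beta=2/w$, where it equals $1-2/w$. ∎

## 5. Constructing symbolic extensions

### A coding lemma

A *segment* $(x,\ell)$ is the orbit piece $x,Tx,\dots,T^{\ell-1}x$. Its endpoints are $x$ and $T^\ell x$. Suppose that for $k\ge k_0$ we have:

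- integers $n_k\le N_k$, both increasing to infinity;
- finite partitions $\mathcal P_k$ of $X$ into cells of $\rho_{N_k}$-diameter at most $\varepsilon_k$, where $\sum\varepsilon_k\le\varepsilon_0$;
- nonempty families $\mathcal S_k$ of segments with lengths in $[n_k,N_k]$, such that each member of $\mathcal S_{k+1}$ is a concatenation of members of $\mathcal S_k$.

The *type* of $(x,\ell)\in\mathcal S_k$ consists of $\ell$, the start cell $\mathcal P_k(x)$ and the end cell $\mathcal P_k(T^\ell x)$. Let $\Pi_k$ count the pairs of level-$k$ types for which the end cell of the first is within $\rho_{n_k}$-distance $2\sum_{j>k}\varepsilon_j$ of the start cell of the second. If the partitions are nested, count only the pairs for which these two cells are equal.

**Lemma 5.1.** *$X$ is a factor of a minimal subshift $Y$ with $\mathcal C_Y(n_k)\le2N_k\Pi_k$ for all $k$.*

*Proof.* Choose a representative segment of each type. At level $k_0$, let $W_{k_0}(a)$ be the representative of $a$, viewed as a word over a finite subset of $X$. For a type $a$ of level $k+1$, decompose its representative into segments of types $a_1,\dots,a_J$, and put
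$$W_{k+1}(a)=W_k(a_1)\cdots W_k(a_J).$$
By induction, $W_k(a)$ stays letter by letter within $\sum_{j\le k}\varepsilon_j$ of every segment of type $a$.

Let $Y_0$ consist of the sequences all of whose factors occur in words $W_l(a)$ for arbitrarily large $l$. A junction between level-$k$ words arises from a cut point in some higher representative. Each passage to a representative of level $j>k$ moves this point, on either side of the junction, within a cell of $\mathcal P_j$. So every pair of adjacent level-$k$ types is counted by $\Pi_k$. This gives $\mathcal C_{Y_0}(n_k)\le2N_k\Pi_k$.

The set of $(y,x)\in Y_0\times X$ with $\rho(y_t,T^tx)\le\varepsilon_0$ for all $t$ is nonempty, compact and invariant. Let $\mathcal J$ be a minimal subset. We claim that $\mathcal J$ is a graph over its projection $Y$.

Suppose $(y,x),(y,x')\in\mathcal J$, and put $\xi=\xi(x,x')$. The polynomial $A^t\xi$ is bounded, so $A\xi=\xi$. Hence $g=\exp\xi$ commutes with $\tau$. The minimal set $(\mathrm{id}\times g)\mathcal J$ meets $\mathcal J$, so the two are equal. Therefore $\rho(g^jx,x)\le2\varepsilon_0$ for all $j$. If $\xi\ne0$, this fails for the least $j$ with $j|\xi|>4\varepsilon_0$. So $x'=x$.

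A compact graph defines a continuous map. This map is equivariant, and it is onto because $X$ is minimal. ∎

### The upper bound in Theorem B

For $k\ge k_0$, with $k_0$ large, put
$$n_k=(k!)^2,\qquad N_k=30n_k,\qquad\varepsilon_k=k^{-2},\qquad\theta_k=5K\sum_{j\ge k}\varepsilon_j.$$
Let $\mathcal P_k$ be a Voronoi partition of a maximal $\varepsilon_k/2$-separated set for $\rho_{N_k}$. A $\rho_{n_k}$-ball of radius $O(\theta_k)$ meets at most $k^{O(1)}$ cells.

*Sections.* Put $Z_{k_0-1}=X$. Let $E_k$ be a maximal $(n_k,\varepsilon_k)$-packing in $Z_{k-1}$, and put
$$Z_k=B_{n_k}(E_k,2K\varepsilon_k),\qquad\Sigma_k=B_{n_k}(E_k,\theta_k).$$
Then $\Sigma_{k+1}\subset\Sigma_k$. By Lemma 4.1(b) and induction, every point visits $Z_k$ at some time $|t|\le2n_k$.

*Permitted lengths.* Fix $k$, and write $n=n_k$ and $\varepsilon=\varepsilon_k$. For each cell $P'$ choose $g(P')\in[10n,14n]$ such that $T^{-g(P')}P'$ meets $Z_k$. Then $T^{-g(P')}P'\subset B_n(E_k,3K\varepsilon)$.

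Partition the integers of $[n,30n]$ into $O(\log n)$ intervals, so that any $\ell,\ell^*$ in one interval satisfy
$$|\ell-\ell^*|\le\min\big(n,\ \tfrac12|\ell^*-g(P')|\big).\tag{4}$$
Let $P,P'$ be cells meeting $\Sigma_k$. From each of these intervals select one $\ell$ with $T^\ell P\cap P'\ne\emptyset$, if there is one. Call the selected set $D(P,P')$.

Let $\mathcal S_k$ consist of the segments $(x,\ell)$ with both endpoints in $\Sigma_k$ and with $\ell\in D(\mathcal P_k(x),P')$ for some $P'$.

**Claim.** *Every segment $(x,L)$ with endpoints in $\Sigma_k$ and $L\ge n_{k+1}$ is a concatenation of members of $\mathcal S_k$.*

*Proof.* Working backwards from $L$, define times $0=s_0<s_1<\dots<s_J=L$ by
$$s_i=s_{i+1}-g(\mathcal P_k(T^{s_{i+1}}x))\qquad(i\ge1),$$
stopping when $s_1\in[10n,24n)$. For $0<i<J$, the point $T^{s_i}x$ lies in $B_n(E_k,3K\varepsilon)$. Also $J\ge(k+1)^2/24>\log_2n+3$.

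Now construct the actual cuts $t_i$ forwards, with $t_0=0$ and $|t_i-s_i|\le n$. Given $t_i$, let $P$ and $P'$ be the cells of $T^{t_i}x$ and $T^{s_{i+1}}x$. The length $\ell^*=s_{i+1}-t_i$ lies in $[9n,25n]$, and $T^{\ell^*}P$ meets $P'$. Take $\ell\in D(P,P')$ in the same interval as $\ell^*$, and put $t_{i+1}=t_i+\ell$.

Since $T^\ell P$ meets $P'$, the point $T^{t_{i+1}}x$ is within $(K+1)\varepsilon$ of $T^{s_{i+1}}x$ for $\rho_n$. So it lies in $\Sigma_k$ when $i+1<J$. By (4), $|t_1-s_1|\le n$, and
$$|t_{i+1}-s_{i+1}|\le\tfrac12|t_i-s_i|\qquad(i\ge1).$$
These are integers, so $t_J=s_J=L$. ∎

Thus Lemma 5.1 applies, and it remains to bound $\Pi_k$.

Fix a cell $P$ and $x\in P$. Suppose $D(P,P')\ne\emptyset$, and let $e\in E_k$ be such that $P'$ meets $B_n(e,\theta_k)$. Then $\rho_n(T^\ell x,e)\le2\theta_k$ for some $\ell\in[n,30n]$. Choose $j\le30$ with $|jn-\ell|\le n/2$. The point $T^{jn-\ell}e$ is within $2K\theta_k$ of $T^{jn}x$, and the ball of radius $\varepsilon/K$ around it lies in the tube of $e$.

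The tubes are disjoint, so at most $k^{O(1)}$ points $e$, and hence at most $k^{O(1)}$ cells $P'$, can occur. Therefore at most $k^{O(1)}$ types start in $P$. By Lemma 4.1(a),
$$\Pi_k\le k^{O(1)}|E_k|\le k^{O(1)}\Phi(n_k)/n_k.$$
So $\mathcal C_Y(n_k)\le k^{O(1)}\Phi(n_k)$. For $n_{k-1}\le n\le n_k$ we have $n_k/n\le k^2$ and $k\lesssim\log n$. Monotonicity of $\mathcal C_Y$ and Lemma 4.1(c) complete the proof of Theorem B. ∎

### The topological part of Theorem C(3)

Let $q\ge2$ be a power of $2$. Let $\varepsilon_k$ be the largest power of $2$ not exceeding $k^{-1-\eta/d}$. Let $\mathcal P_k$ consist of the half-open dyadic boxes in $\mathbb T^d$ whose $i$-th side has length $\varepsilon_kq^{-k(d-i)}$. These partitions are nested.

Let $\mathcal S_k$ be the family of first-return segments to $\Sigma_k=\{0\le x_1<q^{-k}\}$. The return times take at most three values [Sl]. They are comparable to $q^k$ because $\alpha$ is badly approximable.

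For $|t|\lesssim q^k$, the image of a box under $T^t$ has extent $O(\varepsilon_kq^{-k(d-i)})$ in the $i$-th coordinate. So the boxes have Bowen diameter $O(\varepsilon_k)$, and $O(1)$ types start or end in each box. The set $\Sigma_k$ consists of $\varepsilon_k^{-d}q^{k(p-1)}$ boxes. For $k_0$ large, Lemma 5.1 gives an extension with $\mathcal C_Y(n)\lesssim n^p(\log n)^{d+\eta}$. ∎

## 6. The logarithmic lower bounds

Fix $0\ne Z\in\mathfrak g_s$ and vectors $\zeta_0=Z,\zeta_1,\dots,\zeta_{r-1}$ with $(A-I)\zeta_j=\zeta_{j-1}$. Put $\zeta=\zeta_1$. The elements $\exp(uZ)$ are central, and
$$T^j\exp(a\zeta)=\exp(ajZ)\exp(a\zeta)T^j.\tag{5}$$

The idea is as follows. A word of length $n$ gives an estimate of the position of a point of $X$ in the direction $Z$. The error in this estimate must be nearly constant over some long range of scales. This confines long orbit segments to a set that is small if there are few words. The next lemma says that such a set cannot be small. Its proof is a quantitative form of Mautner's argument.

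**Lemma 6.1.** *Let $\pi:(Y,\nu)\to(X,\mu)$ be a factor map, $u:Y\to[-1,1]$ measurable, and $V\subset X$ closed. Let $\delta>0$ be sufficiently small, and put $J=\lceil n\delta^{-9}\rceil$. If*
$$\nu\{y:\exp(u(y)Z)T^t\pi y\in V\}\ge\tfrac12\qquad(0\le t<J),$$
*then $\mu(B_n(V,\delta))\ge\frac15$.*

*Proof.* Put $f(x)=\max(0,1-\rho_n(x,V)/\delta)$, $f_v(x)=f(\exp(vZ)x)$, and $c(j,v)=\int (f_v\circ T^j)f\,d\mu$. Substitute $\exp(a\zeta)x$ for $x$ in the integral and use (5). Since $\rho_n(x,\exp(a\zeta)x)\lesssim|a|n$, we get
$$c(j,v)=c(j,v+aj)+O(|a|n/\delta).$$
Take $a=-v/j$. For $|v|\le1$ and $j\ne0$, this gives
$$|\langle(f_v-f)\circ T^j,\,f_v-f\rangle|=|2c(j,0)-c(j,v)-c(j,-v)|\lesssim\min\Big(1,\frac n{\delta|j|}\Big)\le\Big(\frac n{\delta|j|}\Big)^{1/2}.$$
Write $\mathcal A g=J^{-1}\sum_{0\le t<J}g\circ T^t$. Summing the correlations yields $\|\mathcal A(f_v-f)\|_2^2\lesssim\delta^4$.

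Take a grid of $O(1/\delta)$ values $v\in[-1,1]$ with mesh at most $\delta/(2|Z|)$. If $\exp(uZ)x\in V$, then $f_v(x)\ge\frac12$ for the grid point $v$ nearest to $u$. Hence
$$\tfrac14\le\int\max_v\mathcal Af_v\,d\mu\le\int f\,d\mu+\sum_v\|\mathcal A(f_v-f)\|_2\le\mu(B_n(V,\delta))+O(\delta).\qquad∎$$

In both proofs below we use the scales $n_{j+1}=\lceil n_j(\log n_j)^{12}\rceil$, with $n_1$ large. Since $\log n_j=O(j\log j)$,
$$\sum_j1/\log n_j=\infty.\tag{6}$$

*Proof of Theorem C(1).* Let $\pi:Y\to X$ be the factor map and $\nu$ an invariant probability measure on $Y$. It projects to $\mu$ by unique ergodicity. Choose a linear form $\lambda$ with $\lambda(Z)=1$. For a small compact set $\Omega$ and $x$ near it, put
$$U_\Omega(x)=\max_{x'\in\Omega}\lambda(\xi(x,x')).$$
These functions are uniformly Lipschitz. Since $Z$ is central, $U_\Omega(\exp(uZ)x)=U_\Omega(x)-u$ for small $u$.

Let $\Omega_n(y)$ be the image under $\pi$ of the cylinder of $y_{[-2n,2n]}$. Fix a small $\varepsilon>0$. For large $n$, these sets have $\rho_n$-diameter at most $\varepsilon$. The functions $u_n(y)=U_{\Omega_n(y)}(\pi y)$ are nonnegative, $O(\varepsilon)$, and nonincreasing in $n$. By (6), there are infinitely many pairs $(n,n')=(n_j,n_{j+1})$ along which
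$$\int(u_n-u_{n'})\,d\nu=o(1/\log n).$$
We work along these pairs. Fix $\gamma>0$ and put $\delta=\gamma/\log n$.

Let $0\le t\le J+rn$. Then $T^t\Omega_{n'}(y)\subset\Omega_n(S^ty)$, and (N2) gives $u_n(S^ty)\ge u_{n'}(y)-O(t/n')$. By invariance of $\nu$,
$$\|u_n\circ S^t-u_{n'}\|_1\le\int(u_n-u_{n'})\,d\nu+O(t/n')=o(\delta).\tag{7}$$

Choose $C_1$ with $|u_nZ|\le C_1\varepsilon$ for all large $n$. Let $V_y$ be the set of $x$ such that $\rho_n(x,\Omega_n(y))\le C_1\varepsilon$ and
$$|U_{\Omega_n(S^{in}y)}(T^{in}x)|\le\delta\qquad(0\le i<r).\tag{8}$$
There are at most $\mathcal C_Y((r+4)n)$ distinct sets $V_y$. Let $V$ be their union.

The point $\exp(u_{n'}(y)Z)T^t\pi y$ lies in $V_{S^ty}$ as soon as $|u_n(S^{t+in}y)-u_{n'}(y)|\le\delta$ for all $i<r$. By (7) and Lemma 6.1, $\mu(B_n(V,\delta))\ge\frac15$.

We now bound $\mu(B_n(V_y,\delta))$. On this set the $r$ quantities in (8) are $O(\delta)$. For $a\in[-\varepsilon,\varepsilon]^r$ put $\xi_a=\sum_{l<r}a_ln^{-l}\zeta_l$. The map $\exp(\xi_a)$ moves points by $O(\varepsilon)$ for $\rho_n$, and
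$$A^{in}\xi_a=\Big(\sum_{l<r}\frac{i^l}{l!}a_l\Big)Z+O(1/n).$$
So replacing $x$ by $\exp(\xi_a)x$ changes the $i$-th function in (8) by $-\sum_la_li^l/l!+O(1/n)$. The matrix $(i^l/l!)_{0\le i,l<r}$ is invertible. Hence, for each $x$, the set of $a$ with $\exp(\xi_a)x\in B_n(V_y,\delta)$ has measure $O(\delta^r)$. It is empty unless $\rho_n(x,\pi y)=O(\varepsilon)$.

By Fubini's theorem, invariance of $\mu$ and (N3), we get $\mu(B_n(V_y,\delta))\lesssim\delta^rn^{-p}$. Therefore
$$\mathcal C_Y((r+4)n)\gtrsim\gamma^{-r}n^p(\log n)^r$$
for infinitely many $n$, with a constant independent of $\gamma$. Let $\gamma\to0$. ∎

*Proof of Theorem C(2).* Let $\pi:(Y,\nu)\to(X,\mu)$ be the factor map, and write $e(u)=e^{2\pi iu}$. The group $G_s$ acts on $X$ through a compact abelian group, and $\exp(\mathbb RZ)$ acts nontrivially. Take a suitable Fourier component of a smooth function and rescale $Z$ and $\zeta$. We obtain a smooth $F\ne0$ with $|F|\le1$ and
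$$F(\exp(uZ)x)=e(u)F(x).$$
Put $c_j=\int (F\circ T^j)\bar F\,d\mu$. By (5),
$$e(-aj)\,c_j=\int F(\exp(a\zeta)T^jx)\,\overline{F(\exp(a\zeta)x)}\,d\mu(x).$$
Differentiating twice in $a$ gives $c_j=O(j^{-2})$.

Choose a function $h$ on $Y$ depending on finitely many coordinates, with $|h|\le1$ and $\kappa=\int h\,\overline{F\circ\pi}\,d\nu>0$. Put
$$G_y(x)=\frac1n\sum_{0\le t<n}h(S^ty)\overline{F(T^tx)},\qquad b_n(y)=G_y(\pi y).$$
The functions $G_y$ are uniformly Lipschitz for $\rho_n$. They satisfy $\|G_y\|_2^2\lesssim1/n$ and $G_y(\exp(uZ)x)=e(-u)G_y(x)$.

The $b_n$ are ergodic averages, so $b_n\to\kappa$ in $L^2(\nu)$. Moreover $\sum_j\|b_{n_j}-b_{n_{j+1}}\|_2^2<\infty$. This follows from the spectral theorem and the lacunarity of $(n_j)$, since the multiplier of the $n$-th average at $\theta\in[-\frac12,\frac12]$ is both $1+O(n|\theta|)$ and $O(1/(n|\theta|))$.

By (6), $\|b_n-b_{n'}\|_2^2=o(1/\log n)$ along infinitely many pairs $(n,n')=(n_j,n_{j+1})$. Put $\delta=\gamma/\sqrt{\log n}$, and let $L$ be a large fixed integer. For $0\le t\le J+Ln$,
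$$\|b_n\circ S^t-b_{n'}\|_2\le\|b_n-b_{n'}\|_2+2t/n'=o(\delta).\tag{9}$$

Let $V_y$ be the set of $x$ for which both $G_y(x)$ and $G_{S^{Ln}y}(T^{Ln}x)$ are at distance at most $\delta$ from the real interval $[\kappa/2,1]$. For large $n$ there are at most $\mathcal C_Y((L+2)n)$ such sets. Let $V$ be their union. Choose $u(y)\in[-\frac12,\frac12]$ with $e(-u(y))b_{n'}(y)\ge0$. By (9) and the convergence of $b_{n'}$, Lemma 6.1 applies. So $\mu(B_n(V,\delta))\ge\frac15$.

On $B_n(V_y,\delta)$ both functions have modulus at least $\kappa/3$ and argument $O_L(\delta)$. Fix $x$, and consider the points $\exp(a_0Z+a_1\zeta/n)x$ with $|a_0|,|a_1|\le1/(10L)$. By (5), the values of the two functions at such a point are
$$e(-a_0)\,\psi_0(a_1)\qquad\text{and}\qquad e(-a_0-La_1)\,\psi_1(a_1),$$
where $\psi_0,\psi_1$ have Lipschitz constants bounded independently of $L$ and $n$.

Suppose two parameters give points of $B_n(V_y,\delta)$, and let $(\Delta_0,\Delta_1)$ be their difference. Comparing arguments gives
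$$|\Delta_0|,\ |\Delta_0+L\Delta_1|\ \le\ C_2|\Delta_1|+O_L(\delta),$$
with $C_2$ independent of $L$. If $L>3C_2$, then $\Delta_0,\Delta_1=O_L(\delta)$. So the set of such parameters has area $O_L(\delta^2)$.

For $L$ large, this set is empty unless $|G_y(x)|\ge\kappa/4$. By Chebyshev's inequality, that holds on a set of measure $O(1/n)$. Fubini's theorem gives $\mu(B_n(V_y,\delta))\lesssim\delta^2/n$. Thus $\mathcal C_Y((L+2)n)\gtrsim\gamma^{-2}n\log n$ for infinitely many $n$. Let $\gamma\to0$. ∎

## 7. Sharpness in the measurable category

We prove the last assertion of Theorem C. Use the boxes and sections from the end of Section 5 with $d=2$. Now take $q$ large, and let $\varepsilon_k$ be the largest power of $2$ not exceeding $k^{-(1+\eta)/2}$. Then $\sum\varepsilon_k^2<\infty$, and $\varepsilon_k/2\le\varepsilon_{k+1}\le\varepsilon_k$ for large $k$. We make the rounding errors cancel, so that only their squares accumulate.

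A *level-$k$ type* is now a triple $a=(P,P',\ell)$ for which there are a first-return segment $(z_a,\ell)$ to $\Sigma_k$ and a number $|v_a|\le\varepsilon_k$ with
$$z_a\in P,\qquad T^\ell z_a+(0,v_a)\in P'.$$
Fix such $z_a,v_a$. As before, $O(1)$ types start or end in each box. We construct words $W_k(a)$ over a finite subset of $\mathbb T$, and real errors $E_a(t)$, such that
$$W_k(a)_t=(T^tz_a)_2+E_a(t)\pmod1,\qquad\Big|\sum_{0\le t<\ell}E_a(t)\Big|\le\varepsilon_k\ell.\tag{10}$$
At level $k_0$ take $E_a=0$.

*The inductive step.* Let $a$ have level $k+1$. Cut its segment at the successive visits $z_0=z_a,z_1,\dots,z_J$ to $\Sigma_k$. The gaps $\ell_i$ are comparable to $q^k$, and $J\asymp q$. In this step constants do not depend on $q$.

Take real numbers $u_i$ with
$$u_0=u_{J-1}=0,\qquad u_J=v_a,\qquad|u_{i+1}-u_i|\le\varepsilon_k.$$
The boxes of $z_i+(0,u_i)$ and $z_{i+1}+(0,u_{i+1})$, together with $\ell_i$, form a level-$k$ type $a_i$. Put $W_{k+1}(a)=W_k(a_0)\cdots W_k(a_{J-1})$. On the $i$-th piece we may take
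$$E_a=E_{a_i}+u_i+\beta_i.$$
Here $\beta_i$ is an affine function of size $O(\varepsilon_k)$, which compares the orbits of two points in the same box.

The mean of $E_a$ is $\sum(\ell_i/\ell)u_i+O(\varepsilon_k)$. For large $q$ it has opposite signs for the two choices
$$u_i=\pm\tfrac12\varepsilon_k\min(i,J-1-i)\qquad(i<J).$$
Pass from one choice to the other by small changes of one $u_i$ at a time, respecting the constraints. Each change affects two pieces, so it changes the mean by $O(\varepsilon_k/q)$. For large $q$, some intermediate choice has mean at most $\varepsilon_{k+1}$ in absolute value. This gives (10). Now fix $q\ge4$.

*Mean square error.* By (10), every initial partial sum of a level-$k$ error is $O(\sum_{j\le k}\varepsilon_jq^j)=O(\varepsilon_kq^k)$. Summation by parts on a piece gives
$$\sum_tE_{a_i}(t)\big(u_i+\beta_i(t)\big)=O(\varepsilon_k^2q^k).$$
So the largest mean square error increases by $O(\varepsilon_k^2)$ from level $k$ to level $k+1$. For $k_0$ large, it stays below $10^{-4}$ at all levels.

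*Complexity.* Let $Y$ consist of the sequences whose factors occur in words $W_l(a)$ for arbitrarily large $l$. The partitions are nested, and $u_0=0$, $u_J=v_a$. So adjacent level-$k$ types always share a box. Counting as in Lemma 5.1 gives $O(q^k\varepsilon_k^{-2})$ words of some length comparable to $q^k$. Hence $\mathcal C_Y(n)\lesssim n(\log n)^{1+\eta}$.

*The factor map.* Take a limit of the empirical measures of the words $W_k(a)$ paired with the orbits of $z_a$, and then a suitable ergodic component. This gives an ergodic measure $\lambda$ on $Y\times\mathbb T^2$ with
$$\operatorname{Re}\int e(y_0-x_2)\,d\lambda\ge0.99.$$
Its second marginal is Lebesgue measure. The conditional expectation $g=\mathbb E(e(x_2)\mid y)$ has $\|g\|_2^2>0.98$. In the relatively independent self-joining $\lambda'$ of $\lambda$ over $Y$, invariance gives
$$\|g\|_2^2=\int e\big(x_2-x_2'+t(x_1-x_1')\big)\,d\lambda'\qquad(t\in\mathbb Z).$$
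Averaging over $t$ shows that $\lambda'(x_1=x_1')>0.98$.

The mass of the largest atom of the conditional law of $x_1$ given $y$ is invariant, hence constant. It therefore exceeds $0.98$. This atom is unique, and its graph is an invariant set of positive measure. By ergodicity, $x_1$ is a function of $y$.

It follows that $g\circ S=e(x_1)g$. So $e(x_2)\bar g$ is invariant, and equals the nonzero constant $\|g\|_2^2$. Thus $x_2$ is also a function of $y$. The skew shift is therefore a factor of $Y$ equipped with the first marginal of $\lambda$. ∎

## References

[AM] P. Arnoux, C. Mauduit, *Complexité de suites engendrées par des récurrences unipotentes*, Acta Arith. 76 (1996).

[BB] N. Bédaride, J.-F. Bertazzon, *Minoration of the complexity function associated to a translation on the torus*, arXiv:1207.2984.

[BCCSY] V. Berthé, O. Carton, N. Chevallier, W. Steiner, R. Yassawi, *A dynamical view of Tijdeman's solution of the chairman assignment problem*, arXiv:2405.08532.

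[BDM] X. Bressaud, F. Durand, A. Maass, *Necessary and sufficient conditions to be an eigenvalue for linearly recurrent dynamical Cantor systems*, J. London Math. Soc. 72 (2005).

[BL] V. Berthé, S. Labbé, *Uniformly balanced words with linear complexity and prescribed letter frequencies*, EPTCS 63 (2011), 44–52.

[BST] V. Berthé, W. Steiner, J. Thuswaldner, *Multidimensional continued fractions and symbolic codings of toral translations*, J. Eur. Math. Soc. 25 (2023); arXiv:2005.13038.

[Ca] J. W. S. Cassels, *An Introduction to the Geometry of Numbers*, Springer, 1959.

[Ch] N. Chevallier, *Coding of a translation of the two-dimensional torus*, Monatsh. Math. 157 (2009).

[CLL] J. Cassaigne, S. Labbé, J. Leroy, *Almost everywhere balanced sequences of complexity $2n+1$*, arXiv:2102.10093.

[DDMP] S. Donoso, F. Durand, A. Maass, S. Petite, *On automorphism groups of low complexity subshifts*, arXiv:1501.00510, Section 5.3.

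[HKM] B. Host, B. Kra, A. Maass, *Complexity of nilsystems and systems lacking nilfactors*, J. Anal. Math. 124 (2014). Numbering follows arXiv:1203.3778.

[PN] N. Pytheas Fogg, C. Noûs, *Symbolic coding of linear complexity for generic translations of the torus, using continued fractions*, arXiv:2005.12229.

[R] G. Rauzy, *Nombres algébriques et substitutions*, Bull. Soc. Math. France 110 (1982).

[Sl] N. B. Slater, *Gaps and steps for the sequence $n\theta$ mod 1*, Proc. Cambridge Philos. Soc. 63 (1967).

[So] B. Solomyak, *Dynamics of self-similar tilings*, Ergodic Theory Dynam. Systems 17 (1997).
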